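\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\lh}{lh}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\om}{\omega}
\newcommand{\oml}{\omega_1}
\newcommand{\cardc}{\mathfrak{c}}
\newcommand{\card}[1]{\lvert #1\rvert}
\newcommand{\restrict}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\cantor}{{}^{\omega}2}

\title{A homogeneous compactum with rectangular local bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
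We construct in ZFC a zero-dimensional homogeneous compactum in which
every point has a local base of order type $\om\times\oml$. This answers
a question of Milovich, who had shown that $\om\times\om_2$ is impossible.
The space has countable $\pi$-character and cellularity $2^{\aleph_1}$.
Hence, if $2^{\aleph_0}<2^{\aleph_1}$, and in particular under CH,
Van Douwen's Problem has a positive answer: some homogeneous compactum
has cellularity greater than $\cardc$. Under the same hypothesis, the
inequality $\card{X}\leq 2^{\pi\chi(X)}$ can fail for homogeneous compacta.
We also show, in ZFC, that $\oml+1$ is a retract of a homogeneous compactum.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A \emph{compactum}, that is, a compact Hausdorff space, is called
\emph{homogeneous} when its autohomeomorphisms act transitively on it.
The \emph{cellularity} $c(X)$ of $X$ is the supremum of the sizes of
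disjoint families of nonempty open subsets of $X$. Maurice~\cite{maurice}
found a homogeneous compactum of cellularity $\cardc=2^{\aleph_0}$.
Van Douwen's Problem asks whether $\cardc$ can be exceeded~\cite{kunen}.
As far as we know, it has been open in every model of ZFC;
see~\cite{milpin}.

Milovich~\cite{milrect} proposed to approach the problem through the shapes
of local bases. Order neighborhoods by $\supseteq$, and say that two directed
sets have the same \emph{cofinal type} if both embed cofinally in a third.
In all previously known homogeneous compacta, local bases have cofinal type
$[\kappa]^{<\om}$, where $\kappa$ is the character~\cite{milnth,milpin}.
A ``rectangular'' local base, such as one of type $\om\times\kappa$ with
$\kappa$ regular, would force the cellularity to be at least
$\kappa$~\cite[Thm.~2.2]{milrect}. Milovich proved that rectangles which
skip a regular cardinal, such as $\om\times\om_2$, cannot occur at all
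points of a compactum~\cite[Thm.~3.4]{milrect}. He asked whether
$\prod_{i\leq n}\om_i$ occurs in a homogeneous compactum for some
$n\geq 1$~\cite[Question~2.1]{milrect}.

The case $n=1$ is asked again in~\cite{milpin}. There it is shown that the
product of the Cantor set with the lexicographically ordered space
${}^{\oml}2$, all of whose points have type $\om\times\oml$, satisfies a
weakening of homogeneity called pin homogeneity. The same paper lists as
open whether $\oml+1$ is a continuous image of a homogeneous compactum.
We answer both questions.

\begin{theorem}\label{main}
There is a zero-dimensional homogeneous compactum $X$ such that
\begin{enumerate}
\item every point of $X$ has a clopen local base order isomorphic to
$\om\times\oml$;
\item every point of $X$ has a countable local $\pi$-base;
\item $c(X)=\card{X}=2^{\aleph_1}$;
\item for each $\delta<\om_2$, the ordinal space $\delta+1$ is homeomorphic
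to a retract of $X$.
\end{enumerate}
\end{theorem}

The theorem uses no hypothesis beyond ZFC. Its cellularity is the largest
possible for a compactum of character $\oml$, by Arhangel'ski\u\i's Theorem.
It solves Van Douwen's Problem in every model of
$2^{\aleph_0}<2^{\aleph_1}$. We do not solve that problem in models of
$2^{\aleph_0}=2^{\aleph_1}$, and we do not know whether
$\prod_{i\leq n}\om_i$ occurs for $n\geq 2$.

The closest earlier example is due to Van Mill~\cite{vanmill}; see
also~\cite{hart}. It is a compactum of countable $\pi$-weight and
uncountable character that is homogeneous under $\mathrm{MA}+\neg\mathrm{CH}$
but not under CH. Our space has $\pi$-character less than its character
outright. De La Vega~\cite{delavega} proved $\card{X}\leq 2^{t(X)}$ for
homogeneous compacta, where $t$ is tightness, and asked whether
$\card{X}\leq 2^{\pi\chi(X)}$ also holds (see~\cite[Question~3.8]{bella}).
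By Theorem~\ref{main}, it does not if $2^{\aleph_0}<2^{\aleph_1}$.

In Section~\ref{sums}, we collect two standard tools. One is a special case
of Fedorchuk's resolutions~\cite{fedorchuk,watson}, which gives a product
$K*Z$ that attaches a copy of $Z$ to each point of $K$. The other is the
absorption of clopen sets by infinite sums, familiar from proofs of
homogeneity for first countable zero-dimensional spaces.
In Section~\ref{idempotent}, we build spaces $W$ and $Z$ with $W*Z\cong W$
and $Z*Z\cong Z$, such that all points of $W$ look alike once a convergent
sequence of clopen sets is discarded at each of them.
In Section~\ref{twisting}, we place a copy of $W$ over each point of the
Cantor set and glue the copies so that the discarded sequences are absorbed.
Van Mill's space is also fibered over the Cantor set, but it is a resolution,
so its gluing maps are constant on the other fibers. Ours are surjective on
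every fiber. In Section~\ref{rectangles}, we finish the proof of
Theorem~\ref{main} and draw its consequences.

\section{Sums and tails}\label{sums}

A \emph{Boolean space} is a zero-dimensional compactum. A \emph{pointed}
space has a distinguished base point, and pointed maps preserve base points.
We write $(S,x)\cong(S',x')$ if some homeomorphism from $S$ to $S'$ sends
$x$ to $x'$. Topological sums are denoted by $\oplus$.

\begin{definition}
Let $K$ be a Boolean space and let $(Z_k,z_k)$, for $k\in K$, be pointed
Boolean spaces.
\begin{itemize}
\item $\sum_{k\in K}Z_k$ is the set $\bigcup_{k\in K}\{k\}\times Z_k$ with the
weakest topology that makes continuous the projection $\pr$ onto $K$ and,
for each $k$, the map $e_k$ into $Z_k$ given by $e_k(k,w)=w$ and
$e_k(l,w)=z_k$ for $l\neq k$.
\item If every $(Z_k,z_k)$ is $(Z,z)$, then we denote this space by $K*Z$.
If $K$ has a base point $k_0$, then $K*Z$ has base point $(k_0,z)$.
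\end{itemize}
\end{definition}

The maps $\pr$ and $e_k$ identify $\sum_k Z_k$ with the closed set
$$
\Bigl\{(k,\vec w)\in K\times\prod_{l\in K}Z_l:
\forall l\ (k=l\text{ or }w_l=z_l)\Bigr\},
$$
so it is a Boolean space. Each fiber $\{k\}\times Z_k$ is a copy of $Z_k$,
and each \emph{punctured fiber} $\{k\}\times(Z_k\setminus\{z_k\})$ is open.
The map $k\mapsto(k,z_k)$ is continuous, so it embeds $K$ as a retract.

Two more facts are immediate from the definition. If $A\subseteq K$ is
closed, then $A*Z$ is a subspace of $K*Z$. If $f\colon K\to K'$ is a
homeomorphism and $g\colon Z\to Z'$ is pointed and continuous, then the map
$f*g\colon(k,w)\mapsto(f(k),g(w))$ is continuous from $K*Z$ to $K'*Z'$.

\begin{lemma}\label{recognize}
Let $K$ and $(Z_k,z_k)$ be as above, let $S$ be a compactum, and let
$p\colon S\to K$ be continuous. Suppose that, for each $k\in K$, there is a
homeomorphism $h_k\colon p^{-1}\{k\}\to Z_k$ such that
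$h_k^{-1}[Z_k\setminus\{z_k\}]$ is open in $S$. Then
$s\mapsto(p(s),h_{p(s)}(s))$ is a homeomorphism from $S$ to $\sum_k Z_k$.
\end{lemma}
\begin{proof}
The map is a bijection, and its composition with $\pr$ is $p$. Its
composition with $e_k$ equals $h_k$ on the closed set $p^{-1}\{k\}$ and is
constant on the closed set $S\setminus h_k^{-1}[Z_k\setminus\{z_k\}]$.
These two sets cover $S$. Hence, the map is continuous, and $S$ is compact.
\end{proof}

For example, consider the projection of $(K*Z)*Z'$ onto $K$. Its fiber over
$k$ is a copy of $Z*Z'$. Removing the base point of this fiber leaves the
union of the open sets $\{k\}\times(Z\setminus\{z\})\times Z'$ and
$\{(k,z)\}\times(Z'\setminus\{z'\})$. So, we may identify $(K*Z)*Z'$ with
$K*(Z*Z')$.

\begin{definition}
A \emph{tail} at a point $x$ of a Boolean space $S$ is an open
$\sigma$-compact set $O\subseteq S\setminus\{x\}$ such that $O\cup\{x\}$ is
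closed.
\end{definition}

Equivalently, a tail at $x$ is the union of a sequence of pairwise disjoint,
possibly empty, clopen sets $O_k\not\ni x$ that \emph{converges} to $x$,
meaning that each neighborhood of $x$ contains $O_k$ for all but finitely
many $k$. The tails at $x$ are closed under finite unions and under
intersections with clopen sets.

\begin{lemma}\label{swindle}
Let $Y$ be a nonempty Boolean space, and let $A$ be a topological sum of
countably many spaces, each homeomorphic to a clopen subset of $Y$.
\begin{enumerate}
\item $(\om\times Y)\oplus A\cong\om\times Y$.
\item If $A$ and $B$ are disjoint tails at a point $x$ of a Boolean space $S$
and $B\cong\om\times Y$, then $(S,x)\cong(S\setminus A,x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $Y=C\oplus C'$, then $\om\times Y=(\om\times C)\oplus(\om\times C')$, so
$(\om\times Y)\oplus C\cong\om\times Y$. Since $\om\times Y$ is the sum of
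$\om$ copies of itself, (1) follows. For (2), use (1) to choose a
homeomorphism from $A\cup B$ to $B$. It extends to the one-point
compactifications, which are $A\cup B\cup\{x\}$ and $B\cup\{x\}$. Combine
this extension with the identity map of the closed set
$S\setminus(A\cup B)$.
\end{proof}

\section{An idempotent space}\label{idempotent}

\begin{definition}
Given a pointed Boolean space $Y$, let $\Gamma(Y)=\sum_{\xi\in\oml+1}Y_\xi$,
where $Y_\xi=Y$ for $\xi<\oml$ and $Y_{\oml}$ is a singleton. Let $\top$ be
the point of $\Gamma(Y)$ over $\oml$.
\end{definition}

The sets $\pr^{-1}(\xi,\oml]$, for $\xi<\oml$, form a strictly decreasing
clopen local base at $\top$. Each of them is homeomorphic to $\Gamma(Y)$ by
a map fixing $\top$.

Let $D$ be the lexicographically ordered space of all pairs
$(a,\varepsilon)\in{}^{\oml}2\times 2$ such that $\varepsilon=0$ if $a$ is
eventually constant. In other words, we split in two each point of
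${}^{\oml}2$ that is not eventually constant. The order is complete and any
two points are separated by a jump, so $D$ is a Boolean space. Its size is
$2^{\aleph_1}$. We take its minimum $d_0$ as base point. For each
$s\in{}^{<\oml}2$, the set $D_s=\{(a,\varepsilon)\in D:s\subseteq a\}$ is a
closed interval order isomorphic to $D$.

\begin{lemma}\label{linegerm}
At each $d\in D$ there is a tail $O$ such that
$(D\setminus O,d)\cong(\Gamma(D),\top)$.
\end{lemma}
\begin{proof}
Interchanging $0$ and $1$ induces an order-reversing bijection of $D$. So,
we may assume that $d=(a,0)$ and that $a$ takes the value $1$ uncountably
often. The intervals $D_{(a\restrict\alpha)\cat 0}$ with $a(\alpha)=1$
partition $[d_0,d)$. Hence, $[d_0,d]$ consists of $\oml$ consecutive copies
of $D$ followed by $d$. The induced map onto $\oml+1$ is continuous, and each
copy of $D$ becomes open when its minimum is removed. By
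Lemma~\ref{recognize}, $([d_0,d],d)\cong(\Gamma(D),\top)$.

Let $O$ be the set of points above $d$. If $a$ is not eventually constant,
then $O$ is clopen. Otherwise, $O$ is the union of the countably many
intervals $D_{(a\restrict\alpha)\cat 1}$ with $a(\alpha)=0$. In both cases,
$O$ is a tail at $d$.
\end{proof}

The points of $W$ will be transfinite sequences of moves, followed by a stop.
The only restriction on these sequences resembles the parity condition for
infinite games, in that it refers to the least rank that is used cofinally
often. We write $\lh(t)$ for the length of a sequence $t$. Zero and successor
ordinals count as having countable cofinality.

\begin{definition}\label{defW}
Let $N=(\om\times\om)\cup\{\infty\}$ be the one-point compactification of the
discrete space $\om\times\om$, with base point $\infty$. Let $Q=D*N$ and
$q=(d_0,\infty)$.
\begin{itemize}
\item A \emph{stop} is a point $(d,\infty)\in Q$. A \emph{move of rank $j$}
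is a point $(d,(j,n))\in Q$. Note that moves are isolated in $Q$.
\item Let $t$ be a transfinite sequence of moves. If $\cf(\lh(t))\leq\om$,
then $Q_t=Q$. Otherwise, let $j(t)$ be the least rank that occurs cofinally
often in $t$, and let
$$Q_t=\{q\}\cup\{(d_0,(j,n)):j<j(t),\ n<\om\}.$$
In both cases, $Q_t$ is closed in $Q$.
\item $T$ is the class of sequences $t$ of moves such that
$t(\alpha)\in Q_{t\restrict\alpha}$ for all $\alpha<\lh(t)$.
\item $W=\{t\cat s: t\in T\text{ and }s\in Q_t\text{ is a stop}\}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{short}
Every $t\in T$ has length less than $\om_2$. Hence, $T$ and $W$ are sets of
size at most $2^{\aleph_1}$.
\end{lemma}
\begin{proof}
Otherwise, some $t\in T$ has length exactly $\om_2$. Choose $\beta<\om_2$
beyond which $t$ has no move of rank less than $j(t)$. Let $\alpha$ be the
supremum of the first $\oml$ positions beyond $\beta$ at which $t$ has a move
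of rank $j(t)$. Then $\cf(\alpha)=\oml$ and $j(t\restrict\alpha)=j(t)$.
So, $t(\alpha)$ has rank less than $j(t)$, contrary to the choice of $\beta$.
\end{proof}

For $t\in T$, let $W_t=\{x\in W:t\subseteq x\}$ and $w_t=t\cat q$. Define
$f_t\colon W\to Q_t$ by $f_t(x)=x(\lh(t))$ if $x\in W_t$, and $f_t(x)=q$
otherwise. Give $W$ the weakest topology that makes every $f_t$ continuous,
and give it the base point $w_\varnothing$.

\begin{lemma}\label{cones}
$W$ is a Boolean space, and the following hold for all $t\in T$.
\begin{enumerate}
\item $W_t$ is closed, and it is clopen if $\lh(t)$ is a successor.
\item $W_t\setminus\{w_t\}$ is open.
\item If $\cf(\lh(t))\leq\om$, then $x\mapsto t\cat x$ is a homeomorphism
from $W$ to $W_t$, and $W\setminus W_t$ is a tail at $w_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $x\mapsto(f_t(x):t\in T)$ embeds $W$ in the closed set $C$ of all
$\vec a\in\prod_{t\in T}Q_t$ such that, for all $t\in T$ and $\alpha<\lh(t)$,
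either $a_t=q$ or $a_{t\restrict\alpha}=t(\alpha)$. We claim that it is onto
$C$. Given $\vec a\in C$, recursively set $x(\alpha)=a_{x\restrict\alpha}$
until a stop appears, as it must by Lemma~\ref{short}. Then $x\in W$, and
$f_t(x)=a_t$ for all $t\in T$ with $t\subseteq x$. If $t\not\subseteq x$,
then there is a first position $\alpha<\lh(t)$ where $t$ and $x$ differ.
We then have $a_{t\restrict\alpha}=x(\alpha)\neq t(\alpha)$, so
$a_t=q=f_t(x)$. Thus, $W$ is Boolean.

If $\lh(t)=\alpha+1$, then $W_t=f_{t\restrict\alpha}^{-1}\{t(\alpha)\}$, which
is clopen. If $\lh(t)$ is a limit, then
$W_t=\bigcap_{\alpha<\lh(t)}W_{t\restrict(\alpha+1)}$. This proves (1).
For (2), note that $W_t\setminus\{w_t\}=f_t^{-1}[Q_t\setminus\{q\}]$.

Suppose $\cf(\lh(t))\leq\om$. Then $Q_{t\cat u}=Q_u$ for every sequence $u$ of
moves, so $x\mapsto t\cat x$ is a bijection from $W$ to $W_t$. It is
continuous because $f_{t\cat u}(t\cat x)=f_u(x)$, while $f_v$ is constant on
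$W_t$ if $v$ does not extend $t$. Finally, $W_t$ is a countable intersection
of clopen sets, so its complement is a tail at $w_t$ by (2).
\end{proof}

From now on, $Z$ denotes the one-point compactification of $\om\times W$, and
its base point $z$ is the point at infinity. A pointed compactum is a copy
of $(Z,z)$ as soon as the complement of its base point is homeomorphic to
$\om\times W$. This is how we will identify fibers when applying
Lemma~\ref{recognize}.

\begin{lemma}\label{selfsimilar}\
\begin{enumerate}
\item There is a homeomorphism from $W$ to $D*Z$ that sends
$\langle(d,\infty)\rangle$ to $(d,z)$ for each $d\in D$.
\item $W\cong W*Z$.
\item $(Z,z)\cong(Z*Z,(z,z))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Consider $\pr\circ f_\varnothing\colon W\to D$. Its fiber over $d$ consists
of the point $\langle(d,\infty)\rangle$ and the disjoint sets
$W_{\langle(d,i)\rangle}$ for $i\in\om\times\om$, which are clopen copies of
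$W$. Apply Lemma~\ref{recognize}.

(2) Given a sequence $t$ of moves, let $t^+$ result from replacing each move
$(d,(j,n))$ by $(d,(j+1,n))$. If $\cf(\lh(t))>\om$, then $j(t^+)=j(t)+1$.
This has three consequences for all $t$:
\begin{itemize}
\item $t\in T$ if and only if $t^+\in T$;
\item $Q_t$ and $Q_{t^+}$ contain the same stops;
\item if $(d,\infty)\in Q_t$, then $(d,(0,n))\in Q_{t^+}$ for all $n<\om$.
\end{itemize}
Define $\lambda\colon Q\to Q$ by $\lambda(d,(j+1,n))=(d,(j,n))$ and
$\lambda(d,(0,n))=\lambda(d,\infty)=(d,\infty)$. This map is continuous,
being of the form $\id*g$ for a pointed continuous $g\colon N\to N$.

Each $x\in W$ has a unique initial segment of the form $t^+\cat a$ where $a$
is a stop or a move of rank $0$. Set $p(x)=t\cat\lambda(a)\in W$. For every
$u\in T$, we have $u\subseteq p(x)$ if and only if $u^+\subseteq x$, and so
$f_u\circ p=\lambda\circ f_{u^+}$. Thus, $p\colon W\to W$ is continuous.
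Its fiber over $t\cat(d,\infty)$ is
$$
\{t^+\cat(d,\infty)\}\cup\bigcup_{n<\om}W_{t^+\cat(d,(0,n))}.
$$
This is again a point together with $\om$ disjoint clopen copies of $W$, so
Lemma~\ref{recognize} applies.

(3) The complement of the base point in $Z*Z$ is the topological sum of
$\{z\}\times(Z\setminus\{z\})$ and $\om$ copies of $W*Z$. By (2), it is
homeomorphic to $\om\times W$.
\end{proof}

Let $H=\Gamma(W)$. Up to a tail, every point of $W$ looks like the top of $H$.

\begin{lemma}\label{germ}
For each $x\in W$, there are a clopen neighborhood $U$ of $x$ and a tail
$O\subseteq U$ at $x$ such that $(U\setminus O,x)\cong(H,\top)$.
\end{lemma}
\begin{proof}
Let $x=t\cat(d,\infty)$. By Lemma~\ref{short}, $\cf(\lh(t))\leq\oml$.

First, suppose that $\cf(\lh(t))\leq\om$. Use Lemmas~\ref{cones}(3) and
\ref{selfsimilar}(1) to identify $W_t$ with $D*Z$, so that $x=(d,z)$. Let
$O_0$ be the tail at $d$ given by Lemma~\ref{linegerm}. Then
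$$O_1=(O_0\times Z)\cup(\{d\}\times(Z\setminus\{z\}))$$
is a tail at $x$ in the space $W_t$. Set $M=W_t\setminus O_1$ and consider
the composition
$$M\to D\setminus O_0\cong\Gamma(D)\to\oml+1.$$
Its fiber over $\oml$ is $\{x\}$. Every other fiber is a copy of the pointed
space $D*Z\cong W$, and becomes open in $M$ when its base point is removed.
By Lemma~\ref{recognize}, $(M,x)\cong(H,\top)$.

By Lemma~\ref{cones}(2), relatively open subsets of $W_t$ that omit $w_t$ are
open in $W$. So, if $x=w_t$, we may take $U=W$ and
$O=O_1\cup(W\setminus W_t)$. If $x\neq w_t$, choose a relatively clopen
$V\subseteq M$ with $x\in V$, $w_t\notin V$, and $(V,x)\cong(H,\top)$. Then
choose a relatively clopen $U\subseteq W_t$ with $U\cap M=V$ and
$w_t\notin U$. This $U$ is clopen in $W$, and $O=O_1\cap U$ is as required.

Second, suppose that $\cf(\lh(t))=\oml$, so that $x=w_t$. Let $U=W$ and
$O=W_t\setminus\{x\}$. As $Q_t$ is countable, $O$ is a countable union of
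clopen sets $W_{t\cat a}$, so it is a tail at $x$. Choose a continuous
increasing sequence $(\alpha_\xi:\xi<\oml)$ cofinal in $\lh(t)$ such that
$\alpha_0=0$ and every $\alpha_{\xi+1}$ is a successor. Each $\alpha_\xi$ has
countable cofinality. Set
$$
C_\xi=W_{t\restrict\alpha_\xi},\qquad B_\xi=C_\xi\setminus C_{\xi+1},
\qquad b_\xi=w_{t\restrict\alpha_\xi}\in B_\xi.
$$
The sets $B_\xi$ and $\{x\}$ partition $W\setminus O$. The map that sends
$B_\xi$ to $\xi$ and $x$ to $\oml$ is continuous because each $C_{\xi+1}$ is
clopen. Each $B_\xi\setminus\{b_\xi\}$ is open by Lemma~\ref{cones}(2).
So, by Lemma~\ref{recognize}, it remains to show that
$(B_\xi,b_\xi)\cong(W,w_\varnothing)$.

Identify $C_\xi$ with $D*Z$ as before. Then $C_{\xi+1}$ is a clopen subset of
$W_{t\restrict(\alpha_\xi+1)}$, which is one of the $\om$ copies of $W$ that
make up a single punctured fiber. By Lemma~\ref{swindle}(1), what is left of
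that punctured fiber after removing $C_{\xi+1}$ is still homeomorphic to
$\om\times W$. Applying Lemma~\ref{recognize} to the projection
$B_\xi\to D$, we get
$(B_\xi,b_\xi)\cong(D*Z,(d_0,z))\cong(W,w_\varnothing)$.
\end{proof}

\begin{remark}
The tails cannot be omitted from Lemma~\ref{germ}, and $W$ is not
homogeneous. If $t$ consists of $\oml$ moves of rank $0$, then $w_t$ is a
P-point of $W$, but $w_\varnothing$ is not a P-point.
\end{remark}

\section{Twisting over the Cantor set}\label{twisting}

By Lemma~\ref{selfsimilar}(3), we may fix a pointed homeomorphism
$\iota\colon Z\to Z*Z$. Define pointed homeomorphisms $\iota_n\colon Z\to Z*Z$
by
$$
\iota_0=\iota,\qquad
\iota_{n+1}=(\iota^{-1}*\id)\circ(\id*\iota_n)\circ\iota,
$$
where we identify $Z*(Z*Z)$ with $(Z*Z)*Z$. Let $\tau_n=\pr\circ\iota_n$ for
$n<\om$, and let $\tau_\om=\id$. These are pointed continuous maps from $Z$
to $Z$.

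\begin{lemma}\label{cocycle}
If $n<\om$ and $m\leq\om$, then
$\iota_n\circ\tau_{n+1+m}=(\id*\tau_m)\circ\iota_n$. Hence,
$\tau_n\circ\tau_l=\tau_n$ whenever $n<l\leq\om$.
\end{lemma}
\begin{proof}
The case $m=\om$ is trivial, so assume $m<\om$. Write $u\cdot v$ for
$\iota^{-1}(u,v)$. By definition,
$$
\iota_n(v)=(v',v'')\quad\text{implies}\quad
\iota_{n+1}(u\cdot v)=(u\cdot v',v'').
$$
In particular, $\tau_{m+1}(u\cdot v)=u\cdot\tau_m(v)$ for all $m$, which is
the case $n=0$. If the identity holds for $n$ and $\iota_n(v)=(v',v'')$, then
$$
\iota_{n+1}(\tau_{n+2+m}(u\cdot v))=\iota_{n+1}(u\cdot\tau_{n+1+m}(v))
=(u\cdot v',\tau_m(v'')),
$$
so it holds for $n+1$. Composing with $\pr$ gives the last assertion.
\end{proof}

For $y,y'\in\cantor$, let $\Delta(y,y')$ be the first position where they
differ, with $\Delta(y,y)=\om$. For $s\in{}^{<\om}2$, let $[s]$ be the set of
its extensions in $\cantor$.

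\begin{definition}
Given a Boolean space $K$, let $X(K)$ be the set $\cantor\times K\times Z$
with the weakest topology that makes the following maps continuous:
\begin{itemize}
\item $\pi\colon X(K)\to\cantor$, where $\pi(y,k,w)=y$;
\item $r_y\colon X(K)\to K*Z$ for each $y\in\cantor$, where
$r_y(y',k,w)=(k,\tau_{\Delta(y,y')}(w))$.
\end{itemize}
Define $p_K\colon X(K)\to K$ by $p_K(y,k,w)=k$.
\end{definition}

The map $p_K$ is continuous, as it equals $\pr\circ r_y$ for any $y$.
If $A\subseteq K$ is closed, then $X(A)$ is the subspace $p_K^{-1}A$ of $X(K)$.
A homeomorphism $f\colon K\to K'$ induces the homeomorphism
$(y,k,w)\mapsto(y,f(k),w)$ from $X(K)$ to $X(K')$.

\begin{lemma}\label{compact}
$X(K)$ is a Boolean space.
\end{lemma}
\begin{proof}
The maps $\pi$ and $r_y$ separate points and have Boolean codomains, so only
compactness is in question. Given an ultrafilter on $X(K)$, let $y$ be the
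limit of $\pi$ along it, and then let $(k,w)$ be the limit of $r_y$ along it.
Suppose that $y'\neq y$ and set $n=\Delta(y,y')$. If
$y''\in[y\restrict(n+1)]$, then $\Delta(y',y'')=n<\Delta(y,y'')$. So, by
Lemma~\ref{cocycle},
$$
r_{y'}=(\id*\tau_n)\circ r_y\quad\text{on }\pi^{-1}[y\restrict(n+1)].
$$
This set belongs to the ultrafilter. Hence, $r_{y'}$ has limit
$(k,\tau_n(w))=r_{y'}(y,k,w)$. Thus, the ultrafilter converges to $(y,k,w)$.
\end{proof}

\begin{lemma}\label{shift}
For each $n<\om$ and $s\in{}^{n+1}2$, the formula
$$
\varphi_s(s\cat y,k,w)=(y,(k,w'),w''),\quad\text{where }(w',w'')=\iota_n(w),
$$
defines a homeomorphism from the clopen set $\pi^{-1}[s]\subseteq X(K)$ to
$X(K*Z)$.
\end{lemma}
\begin{proof}
Clearly, $\varphi_s$ is a bijection and $\pi\circ\varphi_s$ is continuous.
We have $\Delta(s\cat y,s\cat y')=n+1+\Delta(y,y')$, so Lemma~\ref{cocycle}
gives $r_y\circ\varphi_s=(\id*\iota_n)\circ r_{s\cat y}$ on $\pi^{-1}[s]$,
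for every $y$. Hence, $\varphi_s$ is a continuous bijection between compacta.
\end{proof}

Taking $n=0$, we obtain a homeomorphism
\begin{equation}\label{halves}
X(K)\cong 2\times X(K*Z)
\end{equation}
that preserves the $K$-coordinate of every point. Next, we describe $X(K)$
as seen from a single fiber of $\pi$.

\begin{definition}
Given a Boolean space $K$, let $E(K)$ be the disjoint union of $K$ and
$\om\times X(K)$.
\begin{itemize}
\item The \emph{level} map $\ell\colon E(K)\to\om+1$ sends $K$ to $\om$ and
$\{n\}\times X(K)$ to $n$.
\item The map $\rho\colon E(K)\to K$ is the identity on $K$ and sends $(n,a)$
to $p_K(a)$.
\item The basic open sets of $E(K)$ are the open subsets of $\om\times X(K)$
and the sets $\ell^{-1}[n,\om]\cap\rho^{-1}V$ with $n<\om$ and $V$ open in $K$.
\end{itemize}
\end{definition}

The space $E(K)$ is Hausdorff and zero-dimensional, and it is a continuous
image of $(\om+1)\times X(K)$, so it is Boolean. If $A\subseteq K$ is closed,
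then $E(A)$ is the subspace $\rho^{-1}A$ of $E(K)$. Every homeomorphism from
$K$ to $K'$ extends to a homeomorphism from $E(K)$ to $E(K')$.

\begin{lemma}\label{view}
For each $y\in\cantor$, there is a homeomorphism from $X(K)$ to $E(K*Z)$ that
sends each $(y,k,w)$ to $(k,w)$.
\end{lemma}
\begin{proof}
Let $s_n=(y\restrict n)\cat(1-y(n))$. Extend the given map on $\pi^{-1}\{y\}$
by sending each $a\in\pi^{-1}[s_n]$ to $(n,\varphi_{s_n}(a))$. The result is
a bijection $\Phi$ that maps each clopen set $\pi^{-1}[s_n]$ homeomorphically
onto level $n$. Moreover, $\ell(\Phi(a))=\Delta(y,\pi(a))$ and
$\rho(\Phi(a))=r_y(a)$ for all $a$. Hence, $\Phi$ is continuous.
\end{proof}

Our example is
$$X=X(W).$$
Since $W*Z\cong W$, Lemma~\ref{view} has the following consequence.

\begin{corollary}\label{everypoint}
For each $a\in X$, there is $x\in W$ such that $(X,a)\cong(E(W),x)$.
In particular, $E(W)\cong X$.
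\end{corollary}

It remains to show that $E$ does not detect the tails of Lemma~\ref{germ}.

\begin{lemma}\label{copies}
If $U\subseteq W$ is clopen and $x\in U$, then $E(U)$ has a tail $B$ at $x$
such that $B\cong\om\times X$ and $\rho[B]=\{x\}$.
\end{lemma}
\begin{proof}
Let $W'\subseteq Z\setminus\{z\}$ be a clopen copy of $W$. Then
$\{x\}\times W'$ is clopen in $U*Z$, so $X(\{x\}\times W')$ is a clopen copy
of $X$ in $X(U*Z)$. By~\eqref{halves}, $X(U)$ contains a clopen copy $X'$ of
$X$ on which $p_U$ has constant value $x$. The clopen sets $\{n\}\times X'$
converge to $x$ in $E(U)$. Let $B$ be their union.
\end{proof}

\begin{lemma}\label{absorb}
If $U\subseteq W$ is clopen, $x\in U$, and $O\subseteq U$ is a tail at $x$,
then $(E(U),x)\cong(E(U\setminus O),x)$.
\end{lemma}
\begin{proof}
Partition $O$ into clopen sets $O_k$, for $k<\om$, that converge to $x$. Set
$M=U\setminus O$ and $U_n=M\cup\bigcup_{k\geq n}O_k$. Let $g\colon U\to M$ be
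the continuous map that fixes $M$ pointwise and sends $O$ to $x$. We treat
the part of $E(U)$ over $O_k$ in two ways, according to whether the level
exceeds $k$.

First, let $A_k=\rho^{-1}O_k\cap\ell^{-1}(k,\om]$. These disjoint clopen sets
converge to $x$, so their union $A$ is a tail at $x$ in $E(U)$. Each $A_k$ is
clopen in $E(W)\cong X$, and $A$ is disjoint from the tail $B$ of
Lemma~\ref{copies}. By Lemma~\ref{swindle}(2),
$(E(U),x)\cong(E(U)\setminus A,x)$. Observe that
$$
E(U)\setminus A=M\cup\bigcup_{n<\om}\bigl(\{n\}\times X(U_n)\bigr).
$$

Second, fix $n<\om$ and consider $g\circ\pr\colon U_n*Z\to M$. Its fiber over
any $m\neq x$ is $\{m\}\times Z$. Its fiber over $x$, with the point $(x,z)$
removed, is the open set
$$
\bigl(\{x\}\times(Z\setminus\{z\})\bigr)\oplus\bigoplus_{k\geq n}(O_k*Z).
$$
Each $O_k*Z$ is clopen in $W*Z\cong W$, so this set is homeomorphic to
$\om\times W$ by Lemma~\ref{swindle}(1). By Lemma~\ref{recognize}, there is a
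homeomorphism $h_n\colon U_n*Z\to M*Z$ with $\pr\circ h_n=g\circ\pr$. Using
$h_n$ and two instances of~\eqref{halves}, we get a homeomorphism
$$
\theta_n\colon X(U_n)\cong 2\times X(U_n*Z)\cong 2\times X(M*Z)\cong X(M)
$$
such that $p_M\circ\theta_n=g\circ p_{U_n}$.

Define a bijection $\Theta\colon E(U)\setminus A\to E(M)$ by using the
identity on $M$ and $\theta_n$ on level $n$. It is continuous on each finite
level, and it satisfies $\ell\circ\Theta=\ell$ and
$\rho\circ\Theta=g\circ\rho$. Hence, $\Theta$ is continuous. So, it is a
homeomorphism, and it fixes $x$.
\end{proof}

\begin{theorem}\label{homogeneous}
Every $a\in X$ has a clopen neighborhood $V$ with $(V,a)\cong(E(H),\top)$.
Therefore, $X$ is homogeneous.
\end{theorem}
\begin{proof}
By Corollary~\ref{everypoint}, it is enough to find such a neighborhood of
each $x\in W$ in $E(W)$. Let $U$ and $O$ be as in Lemma~\ref{germ}. Then
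$E(U)$ is a clopen neighborhood of $x$ in $E(W)$ and, by Lemma~\ref{absorb},
$$(E(U),x)\cong(E(U\setminus O),x)\cong(E(H),\top).$$

Now let $a,b\in X$ be distinct. There is a homeomorphism $h$ from a clopen
neighborhood $V$ of $a$ to a clopen neighborhood of $b$ such that $h(a)=b$.
Shrink $V$ so that $V\cap h[V]=\varnothing$. Use $h$ on $V$, $h^{-1}$ on
$h[V]$, and the identity elsewhere to get an autohomeomorphism of $X$ that
sends $a$ to $b$.
\end{proof}

\section{Rectangles, cellularity, and retracts}\label{rectangles}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{compact} and Theorem~\ref{homogeneous}, $X$ is a
zero-dimensional homogeneous compactum.

(1) For $\xi<\oml$, let $H_\xi=\pr^{-1}(\xi,\oml]\subseteq H$. The sets
$$
V(n,\xi)=\ell^{-1}[n,\om]\cap\rho^{-1}H_\xi\qquad(n<\om,\ \xi<\oml)
$$
form a clopen local base at $\top$ in $E(H)$. Since $(\ell,\rho)$ maps $E(H)$
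onto $(\om+1)\times H$, we have $V(n,\xi)\supseteq V(n',\xi')$ if and only if
$n\leq n'$ and $\xi\leq\xi'$. Now apply Theorem~\ref{homogeneous}.

(2) By Corollary~\ref{everypoint} and Lemma~\ref{copies}, a sequence of
nonempty clopen sets converges to each point of $X$. Such a sequence is a
local $\pi$-base.

(3) The punctured fibers of $D*Z\cong W$ are $2^{\aleph_1}$ disjoint nonempty
open sets, and $p_W$ maps $X$ continuously onto $W$. So,
$c(X)\geq 2^{\aleph_1}$. By Lemma~\ref{short}, $\card{X}\leq 2^{\aleph_1}$.

(4) For fixed $y\in\cantor$, the map $x\mapsto(y,x,z)$ is a continuous right
inverse of $p_W$. So, it suffices to embed $\delta+1$ as a retract of $W$.

We first check by induction that $T$ has an element of every length
$\delta<\om_2$. If $t\in T$ has length $\delta$, then
$t^+\cat(d_0,(0,0))\in T$ has length $\delta+1$, where $t^+$ is as in the
proof of Lemma~\ref{selfsimilar}. If $\delta$ is a limit, then
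$\cf(\delta)\leq\oml$, so $\delta$ can be partitioned into bounded intervals
whose minima have countable cofinality. Fill each interval with an element of
$T$ of the appropriate length. The concatenation is in $T$ because
$Q_{t\cat u}=Q_u$ whenever $\cf(\lh(t))\leq\om$.

Now fix $t\in T$ of length $\delta$ and define $p\colon W\to\delta+1$ by
$p(x)=\max\{\alpha\leq\delta:x\in W_{t\restrict\alpha}\}$. We have
$p(w_{t\restrict\alpha})=\alpha$. By Lemma~\ref{cones}, $p$ is continuous and
each $p^{-1}\{\alpha\}\setminus\{w_{t\restrict\alpha}\}$ is open. By
Lemma~\ref{recognize}, $W\cong\sum_{\alpha\in\delta+1}p^{-1}\{\alpha\}$, so
$\delta+1$ embeds as a retract of $W$.
\end{proof}

\begin{corollary}
If $2^{\aleph_0}<2^{\aleph_1}$, then there is a homogeneous compactum $X$ such
that $c(X)>\cardc$ and $\card{X}>2^{\pi\chi(X)}$.
\end{corollary}

Theorem~\ref{main} also completes the list of two-sided rectangles that
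occur in homogeneous compacta.

\begin{corollary}\label{twosided}
Let $\kappa\leq\lambda$ be regular infinite cardinals. Some homogeneous
compactum has a local base of cofinal type $\kappa\times\lambda$ if and only
if $\kappa=\om$ and $\lambda\leq\oml$.
\end{corollary}
\begin{proof}
The Cantor set realizes $\om\times\om$, and $X$ realizes $\om\times\oml$.
If $\kappa>\om$, then a point of type $\kappa\times\lambda$ is a nonisolated
P-point, but every infinite compactum has a point that is not a P-point.
For $\kappa=\om$ and $\lambda>\oml$, we use Theorem~3.4 of~\cite{milrect}.
It says that, for each regular infinite $\mu$, every compactum has a point
whose neighborhood filter does not have the type of any $P\times R$ where $P$
has cofinality less than $\mu$ and $R$ is $\mu^+$-directed with no maximum.
Take $\mu=\oml$.
\end{proof}

Todor\v cevi\'c~\cite{todorcevic} proved that, under PFA, every directed set
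of size at most $\aleph_1$ has one of the cofinal types $1$, $\om$, $\oml$,
$\om\times\oml$, and $[\oml]^{<\om}$. Corollary~\ref{twosided} excludes $\oml$
from homogeneous compacta. The other four types are realized by a singleton,
the Cantor set, $X$, and the Cantor cube of weight $\oml$.

\begin{corollary}[PFA]
The cofinal types of local bases in homogeneous compacta of character at most
$\oml$ are exactly $1$, $\om$, $\om\times\oml$, and $[\oml]^{<\om}$.
\end{corollary}

Our construction does not directly extend to larger rectangles. If $\oml$ is
replaced by $\om_2$ in Section~\ref{idempotent}, then the sets to be discarded
in Lemma~\ref{germ} need not be $\sigma$-compact, and the proof of
Lemma~\ref{absorb} no longer applies.

\begin{question}
Does some homogeneous compactum have a local base of cofinal type
$\om\times\oml\times\om_2$?
\end{question}

\begin{question}
Does some homogeneous compactum have cellularity greater than $2^{\aleph_1}$?
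Does ZFC prove that some homogeneous compactum has cellularity greater than
$\cardc$?
\end{question}

\end{document}
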